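\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\phi}{\varphi}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{remark}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\numberwithin{equation}{section}

\title[least energy sign-changing solutions]{existence of least energy sign-changing solutions of the Yamabe equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

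\begin{document}

\begin{abstract}
We minimize the energy among all sign-changing solutions of the Yamabe equation on $\R^N$, without imposing any symmetry, and we prove that a minimizer exists in every sufficiently high dimension. In such dimensions the infimum is smaller than the energy of seven bubbles, while no sequence of solutions can split into two, three, four, five or six bubbles, whatever their signs.
\end{abstract}

\maketitle

\section{introduction and main results}

Let $N\geq3$, $2^*=\frac{2N}{N-2}$ and $p=2^*-1$. This paper deals with the Yamabe equation
\begin{equation}\label{eq:Y}
-\Delta u=|u|^{p-1}u\quad\text{in }\R^N,\qquad u\in\cD^{1,2}(\R^N),
\end{equation}
and with the attainability of its least nodal level
\begin{equation}\label{eq:mu}
\mu_N:=\inf\Big\{\frac{E(u)}{\Lambda_N}\,:\,u\text{ solves \eqref{eq:Y} and changes sign}\Big\}.
\end{equation}
Here $E(u):=\int_{\R^N}|\nabla u|^2\,dx$, the space $\cD^{1,2}(\R^N)$ consists of the functions in $L^{2^*}(\R^N)$ with $E(u)<\infty$, and $\Lambda_N:=S_N^{N/2}$, where $S_N$ is the best constant in the Sobolev inequality $S_N\|u\|_{L^{2^*}}^2\leq E(u)$. By stereographic projection, \eqref{eq:Y} is equivalent to the Yamabe equation on the round sphere $\Sp^N$.

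The positive solutions of \eqref{eq:Y} are completely known, see \cite{CGS}. They are the \textit{bubbles}
\begin{equation}\label{eq:bubble}
U_z(x)=c_N\Big(\frac{\delta}{\delta^2+|x-\xi|^2}\Big)^{\frac{N-2}{2}},\qquad z=(\xi,\delta)\in\Hy^{N+1}:=\R^N\times(0,\infty),
\end{equation}
with $c_N=(N(N-2))^{\frac{N-2}{4}}$, and they all have energy $\Lambda_N$. Sign-changing solutions are far from being classified. The first ones were found by Ding \cite{Ding}. Many others have since been obtained by gluing \cite{dPMPP,MM}, by variational methods in classes of symmetric functions \cite{Clapp,CSS} and by ODE methods \cite{FP}. As for their energy, testing \eqref{eq:Y} with the positive and negative parts of $u$ shows that $\mu_N\geq2$, and Weth \cite{Weth} proved that in fact $\mu_N>2$.

It is then natural to ask whether \eqref{eq:Y} has a first excited state, that is, whether $\mu_N$ is achieved. In a symmetry class for which the Sobolev embedding is compact, there is a sign-changing solution of least energy within that class, see \cite{CSS}. Without symmetry the usual minimization over the nodal Nehari set fails, because its level is $2\Lambda_N$ and is not attained. One has to work with a minimizing sequence of exact solutions, and such a sequence may a priori break up into bubbles of both signs. To our knowledge, the existence of a minimizer for \eqref{eq:mu} has not been established in any dimension. Our first main result provides one in all but finitely many dimensions.

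\begin{thm}\label{thm:main}
There exists $N_0\geq3$ such that for all $N\geq N_0$, the infimum $\mu_N$ is achieved.
\end{thm}

The proof rests on the strict inequality $\mu_N<7$, together with the fact that minimizing sequences are compact when this inequality holds and $N$ is large. The inequality comes from letting $N\to\infty$. In this limit the Sobolev quotient on the sphere degenerates to a logarithmic Sobolev functional, as in \cite{Beckner}, and explicit computations become possible. This gives our second main result.

\begin{thm}\label{thm:level}
Let $\gamma$ denote Euler's constant. Then
\[
\limsup_{N\to\infty}\mu_N\leq\tfrac34\,e^{3/4}+6\,e^{2\gamma-4/3}<6.61 .
\]
\end{thm}

Next we discuss compactness. We equip $\Hy^{N+1}$ with its hyperbolic distance $d$. We say that a sequence $(u_k)$ \textit{splits into $m$ bubbles} if there are signs $s_i\in\{-1,1\}$ and points $z_{i,k}\in\Hy^{N+1}$, $1\leq i\leq m$, such that, as $k\to\infty$,
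\begin{equation}\label{eq:split}
u_k-\sum_{i=1}^m s_iU_{z_{i,k}}\to0\ \text{ in }\cD^{1,2}(\R^N),\qquad d(z_{i,k},z_{j,k})\to\infty\ \text{ for }i\neq j .
\end{equation}
Nothing is assumed on the relative positions or scales, so that towers and clusters are allowed. The theorem of Weth amounts to excluding $m=2$ for sequences of solutions. When there are more bubbles, the interactions between equal signs may cancel those between opposite signs. Our third main result shows that this requires many bubbles.

\begin{thm}\label{thm:split}
Let $(u_k)$ be a sequence of solutions of \eqref{eq:Y} which splits into $m\geq2$ bubbles. Then $m\geq5$. Moreover, there exists $N_1$ such that $m\geq7$ whenever $N\geq N_1$.
\end{thm}

To prove it, we first deduce from Pohozaev identities that a splitting produces point charges in $\R^N$ each of which feels zero potential and zero force from the others. Conditions of this type appear, for $N=3$, in the work of Bahri and Xu \cite{BX} on the sign-changing Yamabe problem. They are the subject of a conjecture made there, which was verified for up to five points in \cite{CGJL}. We then let $N\to\infty$. The charges give rise to a packing of horoballs whose contact graph carries a nonzero self-stress, in the language of rigidity theory \cite{Connelly}, and we show that this cannot happen with six horoballs or fewer. For sign-changing blow-up at low energy on other manifolds, we refer to \cite{PV}.

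The numbers $N_0$ and $N_1$ come from a compactness argument and are not explicit. We do not know whether $\mu_N$ is achieved for $3\leq N<N_0$. In these dimensions we only prove that it is achieved unless it is an integer greater than or equal to $5$, see Theorem \ref{thm:compact}. Remark \ref{rem:13} indicates a limitation of the method.

The paper is arranged in the following way. Section \ref{sec:prelim} contains preliminary material and a pointwise estimate for splitting sequences. Theorem \ref{thm:level} is proved in Section \ref{sec:level}, Theorem \ref{thm:split} in Section \ref{sec:split} and Theorem \ref{thm:main} in Section \ref{sec:exist}. The statement on horoballs is proved in Appendix \ref{appendix}.

\section{preliminary}\label{sec:prelim}

We fix here the notation and gather the facts needed later on. We put $\kappa:=\frac{N-2}{2}$, and $\mathbf 1_A$ is the characteristic function of a set $A$. The hyperbolic distance is given by
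\begin{equation}\label{eq:dist}
\cosh d\big((\xi,\delta),(\xi',\delta')\big)=\frac{|\xi-\xi'|^2+\delta^2+\delta'^2}{2\delta\delta'} .
\end{equation}
For $z=(\xi,\delta)$ we write $T_zv:=\delta^{-\kappa}v((\cdot-\xi)/\delta)$. More generally, every isometry $\Phi$ of $\Hy^{N+1}$ induces a M\"obius transformation of $\R^N\cup\{\infty\}$, and hence a linear isometry of $\cD^{1,2}(\R^N)$. The latter maps solutions of \eqref{eq:Y} to solutions, and $U_z$ to $U_{\Phi(z)}$. We also recall that
\begin{equation}\label{eq:inter}
\int_{\R^N}U_z^p\,U_{z'}\,dx\to0\qquad\text{as }d(z,z')\to\infty .
\end{equation}

Solutions of \eqref{eq:Y} are of class $C^2$, by \cite{BK} and elliptic regularity. They satisfy $u=\cI(|u|^{p-1}u)$, where $\cI=(-\Delta)^{-1}$ is the Newtonian potential. The operator $\cI$ has a positive kernel and is bounded from $L^{\frac{2N}{N+2}}(\R^N)$ to $L^{2^*}(\R^N)$.

We will use the global compactness theorem in the following form.

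\begin{prop}[see \cite{Struwe,BC,Solimini}]\label{prop:struwe}
Let $(u_k)$ be a sequence of nonzero solutions of \eqref{eq:Y} with bounded energy. After passing to a subsequence, there exist $m\geq1$, nonzero solutions $v_1,\dots,v_m$ of \eqref{eq:Y} and points $z_{i,k}\in\Hy^{N+1}$, with $d(z_{i,k},z_{j,k})\to\infty$ for $i\neq j$, such that
\[
u_k-\sum_{i=1}^mT_{z_{i,k}}v_i\to0\ \text{ in }\cD^{1,2}(\R^N)\qquad\text{and}\qquad E(u_k)\to\sum_{i=1}^mE(v_i).
\]
\end{prop}

The next lemma is a consequence of conformal invariance.

\begin{lemma}\label{lem:pot}
There is $C=C(N)$ such that for all $z\in\Hy^{N+1}$ and all measurable $A\subset\R^N$,
\[
\cI(\mathbf 1_AU_z^p)\leq C\Big(\int_AU_z^{2^*}dx\Big)^{2/N}U_z\qquad\text{in }\R^N .
\]
\end{lemma}

\begin{proof}
By translation and scaling we may take $z=(0,1)$, and we write $U=U_z$. Let $\pi:\R^N\to\Sp^N$ be the inverse stereographic projection. Up to constant factors, $|x-y|^{2-N}$ equals $|\pi(x)-\pi(y)|^{2-N}U(x)U(y)$, and $U^{2^*}dy$ is the pull-back of the surface measure. Hence
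\[
\frac{\cI(\mathbf 1_AU^p)(x)}{U(x)}=c\int_{\pi(A)}|\pi(x)-\zeta|^{2-N}d\zeta\leq C|\pi(A)|^{2/N},
\]
since among sets of given measure the integral is largest for a cap centered at $\pi(x)$.
\end{proof}

We end the section by showing that, for solutions, the decomposition \eqref{eq:split} also holds pointwise. Estimates of this kind are known in much greater generality, see \cite{DHR} for positive solutions and \cite{Premoselli} for sign-changing ones. In our situation there is a short direct proof.

\begin{prop}\label{prop:pointwise}
Let $(u_k)$ be a sequence of solutions of \eqref{eq:Y} satisfying \eqref{eq:split}. Then, uniformly in $\R^N$,
\[
\Big|u_k-\sum_{i=1}^ms_iU_{z_{i,k}}\Big|\leq o(1)\sum_{i=1}^mU_{z_{i,k}} .
\]
\end{prop}

\begin{proof}
We drop the index $k$ and set $U_i=U_{z_{i,k}}$, $\sigma=\sum_iU_i$ and $\rho=u-\sum_is_iU_i$. Put
\[
\theta_i:=\frac{1}{U_i}\Big(|\rho|+\sum_{j\neq i}U_j\Big).
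\]
By \eqref{eq:split} and \eqref{eq:inter}, we have $\int\theta_iU_i^{2^*}dx\to0$. By Markov's inequality we can choose $\e=\e_k\to0$ such that the sets $K_i:=\{\theta_i\leq\e\}$ satisfy $\int_{\R^N\setminus K_i}U_i^{2^*}dx\to0$. Let $A:=\R^N\setminus\bigcup_iK_i$. Since $A\subset\R^N\setminus K_i$ for every $i$, Lemma \ref{lem:pot} and \eqref{eq:split} give
\begin{equation}\label{eq:small}
\begin{gathered}
\cI(\mathbf 1_{\R^N\setminus K_i}U_i^p)\leq o(1)U_i,\qquad \cI(\mathbf 1_A\sigma^p)\leq o(1)\sigma,\\
\|u\|_{L^{2^*}(A)}=o(1).
\end{gathered}
\end{equation}

We first prove that $|u|\leq2\sigma$ for large $k$. Let $w:=\max\{|u|-2\sigma,0\}\in L^{2^*}(\R^N)$. On $K_i$ we have $|u|\leq(1+\e)U_i$, and everywhere we have $|u|^p\leq(2\sigma)^p+p|u|^{p-1}w$. Therefore, by \eqref{eq:small},
\[
|u|\leq\cI(|u|^p)\leq\big((1+\e)^p+o(1)\big)\sigma+p\,\cI(\mathbf 1_A|u|^{p-1}w).
\]
For large $k$ it follows that $w\leq p\,\cI(\mathbf 1_A|u|^{p-1}w)$. By the boundedness of $\cI$ and H\"older's inequality,
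\[
\|w\|_{L^{2^*}(\R^N)}\leq C\|u\|_{L^{2^*}(A)}^{p-1}\|w\|_{L^{2^*}(\R^N)}=o(1)\|w\|_{L^{2^*}(\R^N)} .
\]
Thus $w=0$ for large $k$.

Now on $K_i$ we have $|u-s_iU_i|\leq\e U_i$ and $\sum_{j\neq i}U_j\leq\e U_i$, while $|u|\leq2\sigma$ on $A$. Consequently
\[
\Big||u|^{p-1}u-\sum_is_iU_i^p\Big|\leq C\e\sum_iU_i^p+C\,\mathbf 1_A\sigma^p\qquad\text{in }\R^N .
\]
Applying $\cI$ and using \eqref{eq:small} once more, we get $|\rho|\leq o(1)\sigma$.
\end{proof}

\section{The nodal level for $N$ large}\label{sec:level}

In this section we prove Theorem \ref{thm:level}. It is convenient to work on $\Sp^N\subset\R^{N+1}$ with its uniform probability measure $d\nu$. With $\pi$ as above, the function $u=U_{(0,1)}\cdot(\phi\circ\pi)$ solves \eqref{eq:Y} if and only if $\phi\in H^1(\Sp^N)$ is a critical point of
\[
J(\phi):=\frac12\|\phi\|^2-\frac1{2^*}\int_{\Sp^N}|\phi|^{2^*}d\nu,\qquad
\|\phi\|^2:=\int_{\Sp^N}\Big(\frac{4|\nabla\phi|^2}{N(N-2)}+\phi^2\Big)d\nu,
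\]
and one has $E(u)=\Lambda_N\|\phi\|^2$. For $\phi\neq0$ we set
\[
Y_N(\phi):=N\max_{t>0}J(t\phi)=\Bigg(\frac{\|\phi\|^2}{\|\phi\|^2_{L^{2^*}(\nu)}}\Bigg)^{N/2}.
\]
Let $H_G$ be the subspace of $H^1(\Sp^N)$ of functions invariant under $G=O(2)\times O(N-1)$. We write $\phi^+=\max\{\phi,0\}$ and $\phi^-=\min\{\phi,0\}$.

We need two lemmas. The first one is the nodal Nehari method \cite{CCN,LWW} in the symmetric setting of \cite{Ding,CSS}, and we include the argument for completeness.

\begin{lemma}\label{lem:nehari}
Let $\psi\in H_G$ with $\psi^+\neq0$ and $\psi^-\neq0$. Then $\mu_N\leq Y_N(\psi^+)+Y_N(\psi^-)$.
\end{lemma}

\begin{proof}
Let $\cM$ be the set of all $\phi\in H_G$ with $\phi^\pm\neq0$ and $J'(\phi)\phi^\pm=0$. Any sign-changing function in $H_G$ is brought into $\cM$ by multiplying its two parts by suitable positive constants, and on $\cM$ we have
\[
NJ(\phi)=\|\phi\|^2=Y_N(\phi^+)+Y_N(\phi^-).
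\]
It is therefore enough to show that $\inf_\cM J$ is attained at a critical point of $J$.

Let $(\phi_k)\subset\cM$ be a minimizing sequence. It is bounded, and the $L^{2^*}$-norms of $\phi_k^\pm$ are bounded away from zero by the Sobolev inequality. The embedding $H_G\hookrightarrow L^{2^*}(\Sp^N)$ is compact, see \cite{Ding}. Hence a subsequence converges weakly to some $\phi$ with $\phi^\pm\neq0$ and $Y_N(\phi^\pm)\leq\liminf_kY_N(\phi_k^\pm)$. After rescaling $\phi^\pm$, we obtain a minimizer $\phi\in\cM$.

Suppose that $J'(\phi)\zeta<0$ for some $\zeta\in H_G$. Pick $\eta\in(0,1)$ so small that, for $(s,t)\in Q:=[1-\eta,1+\eta]^2$ and $0\leq\e\leq\eta$, the function $s\phi^++t\phi^-+\e\zeta$ changes sign and $J'(s\phi^++t\phi^-+\e\zeta)\zeta<0$. Let $\chi:Q\to[0,\eta]$ be continuous with $\chi(1,1)>0$ and $\chi=0$ on $\partial Q$, and put
\[
\phi_{s,t}:=s\phi^++t\phi^-+\chi(s,t)\zeta .
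\]
Since $J(s\phi^++t\phi^-)<J(\phi)$ for $(s,t)\neq(1,1)$, we have $J(\phi_{s,t})<J(\phi)$ on all of $Q$. On $\partial Q$, the continuous map $(s,t)\mapsto\big(J'(\phi_{s,t})\phi_{s,t}^+,J'(\phi_{s,t})\phi_{s,t}^-\big)$ equals
\[
\big((s^2-s^{2^*})\|\phi^+\|^2,\ (t^2-t^{2^*})\|\phi^-\|^2\big).
\]
By the Poincar\'e--Miranda theorem it has a zero in $Q$. At this point $\phi_{s,t}\in\cM$, which contradicts the minimality of $\phi$. Hence $\phi$ is critical in $H_G$, and also in $H^1(\Sp^N)$ by symmetric criticality.
\end{proof}

The second lemma bounds $Y_N$ as $N\to\infty$. For a Lipschitz function $g$ on $[0,\infty)$ with $\int_0^\infty g^2d\tau=1$, we define
\[
\cF(g):=4\int_0^\infty\tau g'(\tau)^2\,d\tau-\int_0^\infty g^2\log g^2\,d\tau-2,
\]
whenever the integrals converge. We also introduce the $G$-invariant function
\[
\tau_N(x):=-\frac{N-1}{2}\log(1-x_1^2-x_2^2),\qquad x\in\Sp^N .
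\]

\begin{lemma}\label{lem:limit}
Let $g$ be a Lipschitz function with compact support in $[0,\infty)$ and $\int_0^\infty g^2d\tau=1$. Put $f(\tau)=e^{\tau/2}g(\tau)$. Then
\[
\limsup_{N\to\infty}Y_N(f\circ\tau_N)\leq e^{\cF(g)} .
\]
\end{lemma}

\begin{proof}
Let $b=\frac{N-1}{2}$ and $t=x_1^2+x_2^2$. We have $\nu(\{t>a\})=(1-a)^b$ for $0\leq a\leq1$, and $|\nabla t|^2=4t(1-t)$. Hence $\tau_N$ has the law $e^{-\tau}d\tau$ under $\nu$, and
\[
|\nabla\tau_N|^2=4b^2(e^{\tau_N/b}-1).
\]
In particular $\phi:=f\circ\tau_N$ satisfies $\int\phi^2d\nu=1$. Jensen's inequality for the probability measure $\phi^2d\nu$ gives
\[
\log\int_{\Sp^N}|\phi|^{2^*}d\nu\geq\frac{2}{N-2}\int_{\Sp^N}\phi^2\log\phi^2\,d\nu .
\]
Together with $\log(1+y)\leq y$, this yields
\begin{align*}
\log Y_N(\phi)&\leq\frac{2}{N-2}\int_{\Sp^N}|\nabla\phi|^2d\nu-\int_{\Sp^N}\phi^2\log\phi^2\,d\nu\\
&=\frac{4(N-1)}{N-2}\int_0^\infty b(e^{\tau/b}-1)f'^2e^{-\tau}d\tau-\int_0^\infty f^2\log(f^2)\,e^{-\tau}d\tau .
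\end{align*}
Since $g$ has compact support, the right-hand side converges to
\[
4\int_0^\infty\tau\Big(g'+\frac g2\Big)^2d\tau-\int_0^\infty g^2(\log g^2+\tau)\,d\tau .
\]
This equals $\cF(g)$, because $4\int_0^\infty\tau gg'\,d\tau=-2$.
\end{proof}

We are now in a position to estimate $\mu_N$.

\begin{proof}[Proof of Theorem \ref{thm:level}]
We use the two normalized functions
\[
g_1(\tau)=\frac{2}{\sqrt3}\Big(1-\frac\tau3\Big)^{3/2}\mathbf 1_{[0,3]}(\tau),\qquad
g_2(\tau)=\frac{\tau-3}{\sqrt{54}}\,e^{-(\tau-3)/6}\,\mathbf 1_{[3,\infty)}(\tau).
\]
For $g_1$ we find
\begin{align*}
4\int_0^\infty\tau g_1'^2\,d\tau&=\frac43\int_0^3\tau\Big(1-\frac\tau3\Big)d\tau=2,\\
-\int_0^\infty g_1^2\log g_1^2\,d\tau&=\log\frac34-12\int_0^1y^3\log y\,dy=\log\frac34+\frac34 .
\end{align*}
For $g_2$ we substitute $y=\tau-3$ and use $\frac1{54}\int_0^\infty y^2e^{-y/3}\log y\,dy=\log3+\frac32-\gamma$. This gives
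\begin{align*}
4\int_0^\infty\tau g_2'^2\,d\tau&=\frac4{54}\int_0^\infty(3+y)\Big(1-\frac y6\Big)^2e^{-y/3}dy=\frac23,\\
-\int_0^\infty g_2^2\log g_2^2\,d\tau&=\log54+3-2\Big(\log3+\frac32-\gamma\Big)=\log6+2\gamma .
\end{align*}
Therefore
\[
e^{\cF(g_1)}=\tfrac34e^{3/4}<1.588,\qquad e^{\cF(g_2)}=6e^{2\gamma-4/3}<5.018 .
\]
Let $g_{2,R}$ be obtained by multiplying $g_2$ by $\min\{1,(R-\tau)^+\}$ and normalizing in $L^2$. Since $g_2$ and $g_2'$ decay exponentially, $\cF(g_{2,R})\to\cF(g_2)$ as $R\to\infty$. We apply Lemma \ref{lem:nehari} to
\[
\psi=e^{\tau_N/2}\big(g_1(\tau_N)-g_{2,R}(\tau_N)\big).
\]
As $g_1g_{2,R}=0$, Lemma \ref{lem:limit} shows that $\limsup_N\mu_N\leq e^{\cF(g_1)}+e^{\cF(g_{2,R})}$. It remains to let $R\to\infty$.
\end{proof}

\section{Splitting into bubbles}\label{sec:split}

This section is devoted to Theorem \ref{thm:split}. We reduce it to a finite dimensional problem, described by the following notion.

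\begin{defi}
A \textit{balanced configuration of size $m\geq2$} in $\R^N$ consists of distinct points $x_1,\dots,x_m\in\R^N$ and nonzero real numbers $q_1,\dots,q_m$ such that the functions $h_i(x):=\sum_{j\neq i}q_j|x-x_j|^{2-N}$ satisfy
\begin{equation}\label{eq:bal}
h_i(x_i)=0\quad\text{and}\quad\nabla h_i(x_i)=0\qquad\text{for }i=1,\dots,m .
\end{equation}
\end{defi}

The reduction is given by the next result.

\begin{prop}\label{prop:balanced}
If a sequence of solutions of \eqref{eq:Y} splits into $m\geq2$ bubbles, then $\R^N$ contains a balanced configuration of size at most $m$.
\end{prop}

\begin{proof}
We pass to subsequences without further notice. The idea is to view the bubbles from the midpoint of the closest pair. We may assume that
\[
D_k:=d(z_{1,k},z_{2,k})=\min_{i\neq j}d(z_{i,k},z_{j,k}).
\]
By M\"obius invariance we may also assume that the midpoint of $z_{1,k}$ and $z_{2,k}$ is $o=(0,1)$. The triangle inequality then gives
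\begin{equation}\label{eq:far}
d(z_{i,k},o)\geq D_k/2\quad\text{for all $i$, with equality for }i=1,2 .
\end{equation}
Since $D_k\to\infty$, each $z_{i,k}=(\xi_{i,k},\delta_{i,k})$ converges to a point of $\R^N\cup\{\infty\}$. After applying one more isometry fixing $o$, none of these limits is $\infty$. Thus $\xi_{i,k}\to x_i\in\R^N$ and $\delta_{i,k}\to0$.

Put $\eta_k=e^{-D_k/2}$. By \eqref{eq:dist} we have $2\delta_{i,k}\cosh d(z_{i,k},o)\to1+|x_i|^2$. Hence, by \eqref{eq:far},
\[
\delta_{i,k}/\eta_k\to r_i\in[0,\infty),\qquad r_1,r_2>0 .
\]
Let $I=\{i:r_i>0\}$. For distinct $i,j\in I$, formula \eqref{eq:dist} shows that
\[
\frac{|x_i-x_j|^2}{r_ir_j}=\lim_{k\to\infty}2\eta_k^2\cosh d(z_{i,k},z_{j,k})\geq1 .
\]
So the points $x_i$ with $i\in I$ are distinct. We claim that they form a balanced configuration with $q_i:=s_ir_i^\kappa$.

Let $v_k:=u_k/(c_N\eta_k^\kappa)$. By Proposition \ref{prop:pointwise} and \eqref{eq:bubble},
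\[
v_k\to h:=\sum_{i\in I}q_i|\cdot-x_i|^{2-N}
\]
locally uniformly in $\R^N\setminus\{x_1,\dots,x_m\}$. Moreover $-\Delta v_k=\lambda_k|v_k|^{p-1}v_k$ in $\R^N$, with $\lambda_k=(c_N\eta_k^\kappa)^{p-1}\to0$. By elliptic estimates, the convergence therefore holds in $C^1_{loc}(\R^N\setminus\{x_1,\dots,x_m\})$.

Fix $i\in I$. Let $B$ be the ball of center $x_i$ and radius $R$, where $R$ is smaller than every nonzero distance $|x_i-x_j|$, $1\leq j\leq m$, and let $n$ be its outer normal. We multiply the equation for $v_k$ by $\nabla v_k$ and by $(x-x_i)\cdot\nabla v_k+\kappa v_k$, and integrate over $B$. Since the exponent is critical, only boundary terms remain:
\begin{gather*}
\int_{\partial B}\Big(\partial_nv_k\nabla v_k-\frac12|\nabla v_k|^2n+\frac{\lambda_k}{2^*}|v_k|^{2^*}n\Big)=0,\\
\int_{\partial B}\Big(R(\partial_nv_k)^2-\frac R2|\nabla v_k|^2+\kappa v_k\partial_nv_k+\frac{\lambda_kR}{2^*}|v_k|^{2^*}\Big)=0 .
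\end{gather*}
These identities hold however many bubbles concentrate inside $B$. Letting $k\to\infty$, we get
\begin{equation}\label{eq:poh}
\begin{gathered}
\int_{\partial B}\Big(\partial_nh\nabla h-\frac12|\nabla h|^2n\Big)=0,\\
\int_{\partial B}\Big(R(\partial_nh)^2-\frac R2|\nabla h|^2+\kappa h\,\partial_nh\Big)=0 .
\end{gathered}
\end{equation}
Write $h=q_i|\cdot-x_i|^{2-N}+h_i$, with $h_i$ smooth near $x_i$. In both integrals the terms quadratic in $q_i$ contribute zero. As $R\to0$, the integrals in \eqref{eq:poh} tend respectively to
\[
(2-N)|\Sp^{N-1}|\,q_i\nabla h_i(x_i)\qquad\text{and}\qquad\kappa(2-N)|\Sp^{N-1}|\,q_ih_i(x_i).
\]
This proves \eqref{eq:bal}.
\end{proof}

We next rewrite \eqref{eq:bal} in a conformally invariant way. By a \textit{Minkowski space} we mean a real vector space with a symmetric bilinear form $\la\cdot,\cdot\ra$ of signature $(1,l)$, $l\geq1$. A \textit{null family} is a family of at least two vectors $Z_i$ such that
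\[
\la Z_i,Z_i\ra=0\qquad\text{and}\qquad g_{ij}:=\la Z_i,Z_j\ra>0\quad\text{for }i\neq j .
\]
Its span contains a vector of positive square, and so it is again a Minkowski space. We will repeatedly use the following two facts.
\begin{itemize}
\item[(F1)] A null family of two or three vectors is linearly independent.
\item[(F2)] A null family with $g_{ij}=b_ib_j$ for all $i\neq j$ and some numbers $b_i>0$ is linearly independent.
\end{itemize}
Indeed, in (F1) the Gram determinant is $-g_{12}^2$ or $2g_{12}g_{13}g_{23}$. In (F2) the Gram matrix of the vectors $Z_i/b_i$ has zeros on the diagonal and ones elsewhere, so it is invertible.

\begin{lemma}\label{lem:lorentz}
Suppose that $\R^N$ contains a balanced configuration of size $m$. Then there are a null family $Z_1,\dots,Z_m$ and a symmetric matrix $(\omega_{ij})$ such that
\begin{equation}\label{eq:stress}
\sum_{j=1}^m\omega_{ij}Z_j=0\quad\text{for all }i,\qquad|\omega_{ij}|=g_{ij}^{-N/2}\quad\text{for }i\neq j .
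\end{equation}
Moreover $m\geq5$.
\end{lemma}

\begin{proof}
On $\R\times\R^N\times\R$ we consider the form
\[
\la(a,y,b),(a',y',b')\ra=ab'+a'b-2y\cdot y',
\]
and we put $X(x)=(1,x,|x|^2)$, so that $\la X(x),X(x')\ra=|x-x'|^2$. Write $q_i=s_ir_i^\kappa$ with $s_i=\pm1$ and $r_i>0$. The vectors $Z_i:=X(x_i)/r_i$ form a null family with $g_{ij}=|x_i-x_j|^2/(r_ir_j)$.

For $i\neq j$ let $\omega_{ij}:=s_is_jg_{ij}^{-N/2}$, and set $W_i:=\sum_{j\neq i}\omega_{ij}Z_j$. Since $N/2=\kappa+1$,
\[
\la W_i,X(x)\ra=r_iq_i\sum_{j\neq i}q_j\frac{|x-x_j|^2}{|x_i-x_j|^N}.
\]
By \eqref{eq:bal}, this function of $x$ vanishes at $x_i$ together with its gradient. Being of the form $a|x|^2-2y\cdot x+b$, it equals $a|x-x_i|^2$. This means that $W_i=aX(x_i)$, and \eqref{eq:stress} holds with $\omega_{ii}:=-ar_i$.

By \eqref{eq:stress} the vectors $Z_i$ are linearly dependent, so $m\geq4$ by (F1). If $m=4$, then by (F1) the space of linear relations among them is one-dimensional. Hence $(\omega_{ij})$ has rank one, that is, $\omega_{ij}=\pm a_ia_j$ for some numbers $a_i\neq0$. But then $g_{ij}=|a_ia_j|^{-2/N}$ for $i\neq j$, which contradicts (F2).
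\end{proof}

\subsection{The case of large $N$}

If a null family is normalized by $\min_{i\neq j}g_{ij}=1$, then for large $N$ the weights $g_{ij}^{-N/2}$ single out the pairs with $g_{ij}$ close to $1$. Null vectors correspond to horoballs in hyperbolic space. With a suitable normalization, $g_{ij}\geq1$ means that two horoballs do not overlap, and $g_{ij}=1$ means that they are tangent. We are thus led to the following statement, whose proof is postponed to Appendix \ref{appendix}.

\begin{prop}\label{prop:horo}
Let $Z_1,\dots,Z_m$ be a null family with $m\leq6$ and $g_{ij}\geq1$ for $i\neq j$. Let $(\omega_{ij})$ be a symmetric matrix such that $\omega_{ij}=0$ whenever $g_{ij}>1$, and $\sum_j\omega_{ij}Z_j=0$ for all $i$. Then $\omega=0$.
\end{prop}

We deduce from it the following.

\begin{prop}\label{prop:seven}
There exists $N_1$ such that for $N\geq N_1$, every balanced configuration in $\R^N$ has size at least $7$.
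\end{prop}

\begin{proof}
Otherwise there is $m\leq6$ such that balanced configurations of size $m$ exist along a sequence $N\to\infty$. All limits below are taken along subsequences of this sequence.

Let $Z_i$ and $\omega_{ij}$ be given by Lemma \ref{lem:lorentz}. The span of the $Z_i$ has dimension at most $6$. We may therefore regard them as vectors of the fixed space $\R\times\R^5$, with basis $e_0,\dots,e_5$ and form $\la(t,y),(t',y')\ra=tt'-y\cdot y'$. Multiplying all the $Z_i$ by one constant and $\omega$ by another, and relabelling, we may assume that $\min_{i\neq j}g_{ij}=g_{12}=1$. After an isometry,
\[
Z_1=\frac{e_0+e_1}{\sqrt2},\qquad Z_2=\frac{e_0-e_1}{\sqrt2}.
\]
Write $Z_i=t_i\Theta_i$ with $\Theta_i=(1,\theta_i)$ and $|\theta_i|=1$. Then
\begin{equation}\label{eq:t}
t_i=\frac{\la Z_i,Z_1+Z_2\ra}{\sqrt2}\geq\frac1{\sqrt2},\qquad g_{ij}=t_it_j(1-\theta_i\cdot\theta_j).
\end{equation}
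We may assume that $\theta_i\to\bar\theta_i$, that $t_i\to\bar t_i\in(0,\infty]$, and that $\omega_{ij}\to\bar\omega_{ij}\in[-1,1]$ for $i\neq j$.

Let $I:=\{i:\bar t_i<\infty\}$, which contains $1$ and $2$. For $i\in I$ we have $Z_i\to\bar Z_i$, and these limits form a null family with $\bar g_{ij}\geq1$. In particular the directions $\bar\theta_i$, $i\in I$, are distinct. By \eqref{eq:stress}, we have $|\bar\omega_{12}|=1$, and $\bar\omega_{ij}=0$ whenever $\bar g_{ij}>1$.

The vectors with index outside $I$ are unbounded, so we cannot pass to the limit in each equation of \eqref{eq:stress} separately. Instead we sum over clusters. Fix $i\in I$ and let $C:=\{l:\bar\theta_l=\bar\theta_i\}$, so that $C\cap I=\{i\}$. We take the exterior product of the $l$-th equation with $Z_l$ and sum over $l\in C$. The terms with both indices in $C$ cancel, by the symmetry of $\omega$. This leaves
\begin{equation}\label{eq:cluster}
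\sum_{l\in C}\sum_{j\notin C}\omega_{lj}\,Z_l\wedge Z_j=0 .
\end{equation}
For $l\in C$ and $j\notin C$, the quantity $1-\theta_l\cdot\theta_j$ has a positive limit, and
\[
\omega_{lj}\,Z_l\wedge Z_j=\pm\,g_{lj}^{\,1-N/2}\,\frac{\Theta_l\wedge\Theta_j}{1-\theta_l\cdot\theta_j}.
\]
If $l\notin I$ or $j\notin I$, then $g_{lj}\to\infty$ by \eqref{eq:t}, and this term tends to zero. Hence \eqref{eq:cluster} gives in the limit
\[
\bar Z_i\wedge\sum_{j\in I\setminus\{i\}}\bar\omega_{ij}\bar Z_j=0 .
\]
We can therefore choose $\bar\omega_{ii}$ such that $\sum_{j\in I}\bar\omega_{ij}\bar Z_j=0$. This holds for every $i\in I$. Proposition \ref{prop:horo} now gives $\bar\omega_{12}=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
By Proposition \ref{prop:balanced}, there is a balanced configuration of size at most $m$ in $\R^N$. Its size is at least $5$ by Lemma \ref{lem:lorentz}, and at least $7$ if $N\geq N_1$ by Proposition \ref{prop:seven}.
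\end{proof}

\begin{remark}\label{rem:13}
Balanced configurations do exist. In $\R^6$, put the charge $1$ at each vertex of a regular $11$-gon inscribed in the unit circle of the $(x_1,x_2)$-plane, and the charge $-44$ at each of the points $\pm e_3$. Since $\sum_{j=1}^{10}(2\sin\frac{\pi j}{11})^{-4}=22$, the value of $h_i(x_i)$ is $22-\frac{88}{4}=0$ at the vertices and $\frac{11}4-\frac{44}{16}=0$ at $\pm e_3$. All the points lie on the unit sphere, so $x_i\cdot\nabla h_i(x_i)=-2h_i(x_i)=0$. The other components of $\nabla h_i(x_i)$ vanish by symmetry. Thus Proposition \ref{prop:balanced} alone cannot exclude splitting for all $m$ and $N$.
\end{remark}

\section{Existence of minimizers}\label{sec:exist}

We now combine the results of the two previous sections. We prove Theorem \ref{thm:main} in the following more precise form.

\begin{thm}\label{thm:compact}
Let $N\geq3$, and suppose that $\mu_N$ is not an integer greater than or equal to $5$. Then every minimizing sequence for \eqref{eq:mu} has a subsequence which, after translations and dilations, converges in $\cD^{1,2}(\R^N)$ to a sign-changing solution of energy $\mu_N\Lambda_N$. Moreover, there exists $N_0$ such that the same conclusion holds for all $N\geq N_0$, with no assumption on $\mu_N$.
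\end{thm}

\begin{proof}
Recall that $2\leq\mu_N<\infty$, where the finiteness follows from Lemma \ref{lem:nehari}. Let $(u_k)$ be a minimizing sequence, and let $v_1,\dots,v_m$ be the profiles given by Proposition \ref{prop:struwe}. Then
\begin{equation}\label{eq:sum}
\mu_N\Lambda_N=\sum_{i=1}^mE(v_i),\qquad E(v_i)>0 .
\end{equation}
If some $v_i$ changes sign, then $E(v_i)\geq\mu_N\Lambda_N$ by the definition of $\mu_N$, and \eqref{eq:sum} forces $m=1$. In this case $T_{z_{1,k}}^{-1}u_k\to v_1$ in $\cD^{1,2}(\R^N)$, which is the desired conclusion.

Suppose now that no $v_i$ changes sign. By the maximum principle and \cite{CGS}, each $v_i$ is a bubble up to sign. Thus $T_{z_{i,k}}v_i=s_iU_{z'_{i,k}}$, with $d(z'_{i,k},z_{i,k})$ independent of $k$. It follows that $(u_k)$ splits into $m$ bubbles, and \eqref{eq:sum} gives $m=\mu_N\geq2$. By Theorem \ref{thm:split}, $\mu_N$ is then an integer greater than or equal to $5$. This proves the first assertion.

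By Theorem \ref{thm:level}, there is $N_0\geq N_1$ such that
\[
\mu_N<7\qquad\text{for all }N\geq N_0 .
\]
For such $N$ the second case cannot occur, since Theorem \ref{thm:split} would give $\mu_N=m\geq7$.
\end{proof}

\section{appendix}\label{appendix}

Here we prove Proposition \ref{prop:horo}. Suppose that $\omega\neq0$. After discarding the indices for which the row of $\omega$ vanishes, we may assume that every row is nonzero. Let $\Gamma$ be the graph on $\{1,\dots,m\}$ whose edges are the pairs $i\neq j$ with $\omega_{ij}\neq0$. Thus $g_{ij}=1$ along the edges of $\Gamma$. Each row of $\omega$ is a nontrivial linear relation, so (F1) shows that
\begin{equation}\label{eq:deg}
\text{every vertex of $\Gamma$ has degree at least $3$.}
\end{equation}
Let $V$ be the span of the $Z_i$. We have $\dim V\geq3$ and $\operatorname{rank}\omega+\dim V\leq m\leq6$.

\begin{lemma}\label{lem:dim}
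We have $m=6$, $\dim V=4$ and $\operatorname{rank}\omega=2$.
\end{lemma}

\begin{proof}
If $\operatorname{rank}\omega=1$, then all entries of $\omega$ are nonzero. Hence $g_{ij}=1$ for all $i\neq j$, which contradicts (F2). It remains to exclude $\dim V=3$.

In that case, since all $g_{ij}$ are positive, we can write $Z_i=t_i(1,\theta_i)$ in suitable coordinates, with $t_i>0$ and distinct points $\theta_i$ on the unit circle. Then $g_{ij}=\frac12t_it_j|\theta_i-\theta_j|^2$. If $\theta_a,\theta_b,\theta_c,\theta_d$ are in cyclic order, Ptolemy's theorem gives
\[
\sqrt{g_{ac}g_{bd}}=\sqrt{g_{ab}g_{cd}}+\sqrt{g_{ad}g_{bc}}\geq2 .
\]
So $ac$ and $bd$ cannot both be edges. The edges of $\Gamma$ are therefore noncrossing chords, and $\Gamma$ is contained in a triangulation of a convex polygon. Such a triangulation has a vertex of degree $2$, which contradicts \eqref{eq:deg}.
\end{proof}

By Lemma \ref{lem:dim} we can write
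\[
\omega_{ij}=\beta(w_i,w_j),
\]
where $\beta$ is a nondegenerate symmetric bilinear form on $\R^2$ and $w_1,\dots,w_6$ are nonzero vectors spanning $\R^2$. Let $\Gamma'$ be the complement of $\Gamma$. Vertices in different connected components of $\Gamma'$ are adjacent in $\Gamma$. Hence
\begin{equation}\label{eq:comp}
g_{ij}=1\quad\text{if $i$ and $j$ lie in different components of }\Gamma'.
\end{equation}

\begin{lemma}\label{lem:comp}
Every component of $\Gamma'$ has at most two vertices.
\end{lemma}

\begin{proof}
By \eqref{eq:deg} the degrees in $\Gamma'$ are at most $2$, so its components are paths or cycles. Suppose that $a,b,c,d$ are distinct consecutive vertices of a path in $\Gamma'$. Then $w_a$ and $w_c$ are both $\beta$-orthogonal to $w_b$, hence parallel. As $\beta(w_c,w_d)=0$, we get $\omega_{ad}=0$. So a component with more than three vertices is a $4$-cycle.

Suppose that a component has three vertices $a,b,c$. By (F1), the vectors $Z_a-Z_b$ and $Z_a-Z_c$ span a plane, and the three vectors with index outside the component span a space of dimension $3$. These two subspaces are orthogonal by \eqref{eq:comp}. This is impossible, because $V$ is nondegenerate of dimension $4$.

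Suppose that a component is a $4$-cycle $a,b,a',b'$, and let $c,c'$ be the other two vertices. The plane $\Pi=\operatorname{span}\{Z_c,Z_{c'}\}$ has signature $(1,1)$, and the form is negative definite on $\Pi^\perp$. By \eqref{eq:comp}, the vectors $Z_a,Z_{a'},Z_b$ have the same orthogonal projection $P$ onto $\Pi$. Write $Z_a=P+y$ and $Z_{a'}=P+y'$ with $y,y'\in\Pi^\perp$. Then $y\neq y'$ and $\la y,y\ra=\la y',y'\ra=-\la P,P\ra$. The neighbours of $a$ in $\Gamma$ are $a',c,c'$. Projecting the $a$-th relation onto $\Pi^\perp$, we obtain $\omega_{aa}y+\omega_{aa'}y'=0$ with $\omega_{aa'}\neq0$. Hence $y'=-y$, that is, $Z_a+Z_{a'}=2P$. It follows that
\[
1=g_{aa'}=\la2P,Z_a\ra=\la2P,Z_b\ra=g_{ab}+g_{a'b}\geq2,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:horo}]
By Lemma \ref{lem:comp}, the graph $\Gamma'$ consists of $\ell\leq3$ disjoint edges and of isolated vertices. For an edge $\{a,a'\}$ of $\Gamma'$ we put
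\[
D_a:=Z_a-Z_{a'},\qquad M_a:=\tfrac12(Z_a+Z_{a'}).
\]
We have $\la D_a,D_a\ra=-2g_{aa'}\neq0$ and $\la D_a,M_a\ra=0$. By \eqref{eq:comp}, $D_a$ is also orthogonal to $Z_j$ for all $j\notin\{a,a'\}$. We show that each value of $\ell$ leads to a contradiction.

\smallskip
\noindent\textbf{The case $\ell\leq1$.} There are five vertices which are pairwise adjacent in $\Gamma$. By (F2) the corresponding vectors are linearly independent, whereas $\dim V=4$.

\smallskip
\noindent\textbf{The case $\ell=2$.} Let $\{a,a'\}$ and $\{b,b'\}$ be the edges of $\Gamma'$, and let $c,c'$ be its isolated vertices, so that $g_{cc'}=1$. The orthogonal complement of $\operatorname{span}\{D_a,D_b\}$ in $V$ is $\operatorname{span}\{Z_c,Z_{c'}\}$, and it contains $M_a$ and $M_b$. By \eqref{eq:comp}, both $M_a$ and $M_b$ have product $1$ with $Z_c$ and with $Z_{c'}$. Therefore $M_a=M_b=Z_c+Z_{c'}$, and $\la M_a,M_b\ra=2$. On the other hand, \eqref{eq:comp} gives $\la M_a,M_b\ra=1$.

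\smallskip
\noindent\textbf{The case $\ell=3$.} Let $\{a,a'\}$ be an edge of $\Gamma'$. Taking the product of the $i$-th relation with $D_a$, we get $g_{aa'}(\omega_{ia'}-\omega_{ia})=0$ for all $i$. Hence $w_a=w_{a'}$, and so $\beta(w_a,w_a)=\omega_{aa'}=0$. The three edges of $\Gamma'$ thus give three nonzero isotropic vectors for $\beta$. A nondegenerate form on $\R^2$ has at most two isotropic lines, so two of these vectors are parallel. This gives $\omega_{ab}=0$ for two vertices $a,b$ in different components of $\Gamma'$, which is impossible.

\smallskip
We conclude that $\omega=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BX} A. Bahri and Y. Xu, \emph{Recent Progress in Conformal Geometry.} Imperial College Press, London, 2007.

\bibitem{Beckner} W. Beckner, \emph{Sobolev inequalities, the Poisson semigroup, and analysis on the sphere $S^n$.} Proc. Nat. Acad. Sci. U.S.A. 89 (1992): 4816--4819.

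\bibitem{BC} V. Benci and G. Cerami, \emph{Existence of positive solutions of the equation $-\Delta u+a(x)u=u^{(N+2)/(N-2)}$ in $\R^N$.} J. Funct. Anal. 88 (1990): 90--117.

\bibitem{BK} H. Brezis and T. Kato, \emph{Remarks on the Schr\"odinger operator with singular complex potentials.} J. Math. Pures Appl. 58 (1979): 137--151.

\bibitem{CGS} L. A. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth.} Comm. Pure Appl. Math. 42 (1989): 271--297.

\bibitem{CCN} A. Castro, J. Cossio and J. M. Neuberger, \emph{A sign-changing solution for a superlinear Dirichlet problem.} Rocky Mountain J. Math. 27 (1997): 1041--1053.

\bibitem{CGJL} H. Chen, J. Ge, K. Jia and Z. Lu, \emph{On a conjecture of Bahri--Xu.} Acta Math. Sin. (Engl. Ser.) 37 (2021).

\bibitem{Clapp} M. Clapp, \emph{Entire nodal solutions to the pure critical exponent problem arising from concentration.} J. Differential Equations 261 (2016): 3042--3060.

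\bibitem{CSS} M. Clapp, A. Salda\~na and A. Szulkin, \emph{Phase separation, optimal partitions, and nodal solutions to the Yamabe equation on the sphere.} Int. Math. Res. Not. IMRN (2021): 3633--3652.

\bibitem{Connelly} R. Connelly, \emph{Rigidity and energy.} Invent. Math. 66 (1982): 11--33.

\bibitem{dPMPP} M. del Pino, M. Musso, F. Pacard and A. Pistoia, \emph{Large energy entire solutions for the Yamabe equation.} J. Differential Equations 251 (2011): 2568--2597.

\bibitem{Ding} W. Ding, \emph{On a conformally invariant elliptic equation on $\R^n$.} Comm. Math. Phys. 107 (1986): 331--335.

\bibitem{DHR} O. Druet, E. Hebey and F. Robert, \emph{Blow-up Theory for Elliptic PDEs in Riemannian Geometry.} Princeton University Press, 2004.

\bibitem{FP} J. C. Fern\'andez and J. Petean, \emph{Low energy nodal solutions to the Yamabe equation.} J. Differential Equations 268 (2020): 6576--6597.

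\bibitem{LWW} J. Liu, Y. Wang and Z.-Q. Wang, \emph{Solutions for quasilinear Schr\"odinger equations via the Nehari method.} Comm. Partial Differential Equations 29 (2004): 879--901.

\bibitem{MM} M. Medina and M. Musso, \emph{Doubling nodal solutions to the Yamabe equation in $\R^n$ with maximal rank.} J. Math. Pures Appl. 152 (2021): 145--188.

\bibitem{Premoselli} B. Premoselli, \emph{A priori estimates for finite-energy sign-changing blowing-up solutions of critical elliptic equations.} Int. Math. Res. Not. IMRN (2024).

\bibitem{PV} B. Premoselli and J. V\'etois, \emph{Sign-changing blow-up for the Yamabe equation at the lowest energy level.} Adv. Math. 410 (2022): 108769.

\bibitem{Solimini} S. Solimini, \emph{A note on compactness-type properties with respect to Lorentz norms of bounded subsets of a Sobolev space.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 12 (1995): 319--337.

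\bibitem{Struwe} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities.} Math. Z. 187 (1984): 511--517.

\bibitem{Weth} T. Weth, \emph{Energy bounds for entire nodal solutions of autonomous superlinear equations.} Calc. Var. Partial Differential Equations 27 (2006): 421--437.

\end{thebibliography}

\end{document}
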